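\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newenvironment{quoted}[1]{\par\medskip\noindent{\bf Theorem~\ref{#1}.}\ \itshape}{\par\medskip}

\newcommand{\dfn}[1]{{\em #1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\lk}{lk}

\begin{document}
\title{Open books and the homology classes of Reeb orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for any contact form on a closed 3--manifold the homology classes of links of closed Reeb orbits form a group, and that on a hyperbolic manifold this group is the entire first homology. If in addition no closed orbit is contractible, then every homology class contains exponentially many closed orbits. No nondegeneracy is assumed.
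\end{abstract}
\maketitle

\section{Introduction}

In \cite{ACH}, Abbas, Cieliebak and Hofer used planar open book decompositions to produce closed Reeb orbits, and their orbits came with homological information. Let $\lambda$ be a smooth contact form on a closed connected 3--manifold $M$. A \dfn{Reeb link} is a nonempty finite sum of closed Reeb orbits with positive integer coefficients. Write
\[\RR(\lambda)\subset H_1(M;\Z)\]
for the set of homology classes of Reeb links. They proved that $0\in\RR(\lambda)$ when $\ker\lambda$ is planar, and conjectured that planarity is unnecessary. Etnyre \cite{Etnyre} showed that the planar structures include all overtwisted ones but miss many fillable ones. Taubes \cite{Taubes07} later proved that $\RR(\lambda)$ is never empty, and his theorem gives $0\in \RR(\lambda)$ when $c_1(\ker\lambda)$ is torsion.

Which classes, then, contain Reeb links? The Floer homology used by Taubes is nonzero in only finitely many classes. The set $\RR(\lambda)$ is closed under addition, but orbits cannot be run backwards and there is no evident way to subtract. Nevertheless:

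\begin{quoted}{group}
For every contact form $\lambda$ on a closed connected 3--manifold $M$, the set $\RR(\lambda)$ is a subgroup of $H_1(M;\Z)$. In particular, every closed Reeb orbit is a component of a null-homologous Reeb link.
\end{quoted}

The conjecture of \cite{ACH} is the part of this statement that concerns the identity element. The size of the group is bounded below by the topology of $M$ alone.

\begin{quoted}{allclasses}
Let $M$ be irreducible and let $X$ be a hyperbolic piece of its JSJ decomposition. For every contact form $\lambda$, the group $\RR(\lambda)$ contains the image of $H_1(X;\Z)$. In particular, if $M$ is hyperbolic then every class in $H_1(M;\Z)$ is represented by a Reeb link.
\end{quoted}

On a hyperbolic manifold, links can be replaced by knots unless some orbit is contractible. Here and below, closed orbits are embedded unless we say otherwise.

\begin{quoted}{single}
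Let $\lambda$ be a contact form on a closed hyperbolic 3--manifold $M$ with no contractible closed orbit. Then there is a $\kappa>0$ such that every class in $H_1(M;\Z)$ contains at least $e^{\kappa T}$ closed orbits of period at most $T$, for all sufficiently large $T$ (depending on the class).
\end{quoted}

The following examples give one consequence and explain the hypotheses.

\begin{example}
By Theorem~\ref{single}, every Reeb flow on a closed hyperbolic 3--manifold has a null-homologous closed orbit. This fails on $T^3$: the form $\cos z\,dx+\sin z\,dy$ has no such orbit, and its group $\RR(\lambda)$ is $\Z^2\subset\Z^3$.
\end{example}

\begin{example}
A circle bundle of nonzero Euler number over a surface of positive genus has a contact form whose orbits are the fibers. Then $\RR(\lambda)$ is finite while $H_1(M;\Z)$ is not. So Theorem~\ref{allclasses} does not extend to Seifert pieces.
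\end{example}

\begin{example}
Let $M$ be hyperbolic and fibered, with $b_1(M)\geq2$, and remove a neighborhood of a section $k$. On what remains, the Thurston--Winkelnkemper form \cite{TW} has Reeb field transverse to the fibers. Extend it over the solid torus by a rotationally symmetric contact form. Every closed orbit then meets the fiber positively or is homologous to a multiple of $k$. Infinitely many classes therefore contain no closed orbit, although all of them contain Reeb links. So Theorem~\ref{single} needs its hypothesis on contractible orbits.
\end{example}

Results like Theorem~\ref{single} are classical in uniformly hyperbolic dynamics, where precise asymptotics are due to Phillips and Sarnak \cite{PS}, Katsuda and Sunada \cite{KS} and Sharp \cite{Sharp}. For generic contact forms Irie \cite{Irie21} found equidistributed Reeb links. For nondegenerate forms on hyperbolic manifolds Colin, Dehornoy and Rechtman \cite{CDR} proved that the entropy is positive. Neither of these two results places orbits in a prescribed class. See \cite{Hutchings26} for a recent survey of three-dimensional Reeb dynamics.

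Like \cite{ACH}, our proofs go through an open book, but one that is adapted to the given flow and has pages of uncontrolled genus. Such open books were constructed for generic forms in \cite{CM, CDHR}. We need them for all forms and include a proof. The main work is to show that a cohomology class which is nonnegative on all closed orbits vanishes on all of them. This is a relative of Boyland's conjecture on rotation sets, proved for the torus in \cite{AZ, LT18} and for the annulus in \cite{CT}. From Addas-Zanata \cite{AZ} we take the idea of bounding deviations with disks bounded by stable and unstable manifolds. From Irie \cite{Irie15, Irie21} we take the idea of testing a local perturbation against the Weyl law for embedded contact homology.

We do not know whether $\RR(\lambda)$ is closed under negation in higher dimensions. It is also natural to ask whether tightness can replace the absence of contractible orbits in Theorem~\ref{single}.

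Section~\ref{background} collects the results we quote. Section~\ref{books} constructs adapted open books and some surface maps derived from them. Theorem~\ref{group} is proved in Section~\ref{sec:group}, and the other two theorems in Section~\ref{sec:hyp}.

\section{Reeb flows and surface maps}\label{background}

Throughout, $R$ is the Reeb field of $\lambda$. The period of a Reeb link is the sum of the periods of its components, counted with multiplicity. Invariant measures are probability measures.

\subsection{Spectral invariants and holomorphic curves}
The spectral invariants of a $U$--tower in embedded contact homology give the following.

\begin{thm}[Cristofaro-Gardiner, Hutchings and Ramos \cite{CGH, CGHR}]\label{weyl}
There are a class $\Gamma\in H_1(M;\Z)$ and real functions $c_1,c_2,\ldots$ on the set of contact forms $\lambda'=e^h\lambda$ such that
\begin{enumerate}
\item $c_k(e^h\lambda)$ is monotone in $h$, and $c_k(a\lambda')=ac_k(\lambda')$ for constants $a>0$;
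\item $c_k(\lambda')$ is the period of a Reeb link of $\lambda'$ in the class $\Gamma$;
\item $c_k(\lambda')^2/k\to2\int_M\lambda'\wedge d\lambda'$ as $k\to\infty$.
\end{enumerate}
\end{thm}

An almost complex structure $J$ on $\R\times M$ is \dfn{adapted} to $\lambda$ if it is translation invariant, sends $\partial_s$ to $R$, and preserves $\ker\lambda$ compatibly with $d\lambda$. For a nondegenerate form, a \dfn{curve} is a $J$--holomorphic map from a possibly disconnected punctured compact surface, nonconstant on each component and asymptotic at the punctures to covers of closed orbits. Its \dfn{action} is the total period of its positive ends. A component is \dfn{trivial} if its image is $\R\times\gamma$ for a closed orbit $\gamma$. Let $\pi\colon\R\times M\to M$ be the projection.

The next statement follows from the max-min definition of the elementary spectral invariants, their monotonicity and their Weyl law.

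\begin{thm}[Hutchings \cite{Hutchings22, Hutchings26}]\label{points}
There are numbers $L_m=O(\sqrt m)$, depending only on $\lambda$, with the following property. For any nondegenerate form $e^h\lambda$ with $h\leq1$, any $J$ adapted to it and any $m$ points of $\R\times M$, some curve of action at most $L_m$ passes through these points.
\end{thm}

If a curve has action at most $L$, then by Stokes' theorem its $d\lambda$--area is at most $L$, and so is the integral of $\lambda$ over each regular slice $\{s=\text{const}\}$. Its area in $[a,b]\times M$ is thus at most $(b-a+1)L$. Hence Taubes' compactness theorem \cite[\S3]{Taubes98} applies to a sequence of such curves for data $(\lambda_n,J_n)\to(\lambda,J)$. A subsequence converges, as currents and in the Hausdorff sense on compact sets, to a proper $J$--holomorphic subvariety with multiplicities. For any orbit $\gamma$, the limit either contains $\R\times\gamma$ or meets this immersed surface in isolated points. By the slice bound, the orbits of the first kind are closed and have total period at most $L$, counted with multiplicity. If $(\lambda_n,J_n)$ is constant and nondegenerate, the limit is again a curve of action at most $L$; see \cite[\S9.4]{Hutchings02} and \cite{Hutchings22}.

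\subsection{Blow-ups and open books}
Let $\Lambda$ be a finite union of closed orbits. Replacing each component by its torus of normal directions gives a compact manifold $N_\Lambda$, diffeomorphic to the exterior of $\Lambda$, to which the flow lifts smoothly. For a closed orbit $\gamma$ with longitude $\ell$ and meridian $m$, let $\theta$ be the rotation number of the linearized flow with respect to $\ell$, and set
\[b(\gamma)=\ell+\theta m.\]
An invariant measure $\nu$ on $N_\Lambda$ has an \dfn{asymptotic cycle} $[\nu]\in H_1(N_\Lambda;\R)$, whose value on a closed 1--form $\eta$ is $\int\eta(R)\,d\nu$. If $\nu$ lives on the torus over $\gamma$, then $[\nu]$ is $b(\gamma)$ divided by the period of $\gamma$.

An \dfn{adapted open book} is a choice of $\Lambda$, the \dfn{binding}, together with a fibration $N_\Lambda\to S^1$ whose fibers, the \dfn{pages}, are connected and transverse to the flow. A page is usually called a Birkhoff section. Its boundary slopes are arbitrary, so the open book need not support $\ker\lambda$. Any closed orbit can be added to the binding. By the theorem of Schwartzman and Fried \cite{Schwartzman, Fried}, $\Lambda$ is such a binding provided that no invariant measure on $N_\Lambda$ has zero asymptotic cycle.

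\begin{lem}\label{positivity}
Let $\lambda$ be nondegenerate, let $C$ be a curve without trivial components, and let $E$ be the union of the orbits at its ends. Let $w\in H^1(M\setminus E;\R)$ be intersection with $\pi(C)$. Then $w(b(\gamma))\geq0$ for every closed orbit $\gamma$, and $w(b(\gamma))\geq1$ if $C$ meets $\R\times\gamma$.
\end{lem}
\begin{proof}
This is the computation in \cite[\S5]{Hutchings16}. Each intersection with $\R\times\gamma$ contributes a positive integer. An end at $\gamma$ with multiplicity $q$ and winding number $\omega$ contributes $q\theta-\omega$ if it is a positive end and $\omega-q\theta$ if it is a negative one. These numbers are nonnegative by \cite{HWZ}.
\end{proof}

\subsection{Surface maps}\label{surfaces}
Let $F$ be an orientation preserving homeomorphism of a compact surface of negative Euler characteristic. It is isotopic to a Nielsen--Thurston normal form $\Phi$. Annuli around the reducing curves and boundary circles separate the surface into \dfn{pieces}, on which $\Phi$ is periodic or pseudo-Anosov. We identify the mapping tori of $F$ and $\Phi$, and view periodic orbits as loops there. We use the following consequences of the list of fixed point classes in \cite{JG}.

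\begin{itemize}
\item[(N1)] A \dfn{regular} periodic point, meaning a nonsingular interior one in a pseudo-Anosov piece, is alone in its fixed point class and has index $\pm1$, for each iterate that fixes it. So its orbit is freely homotopic to a periodic orbit of $F$.
\item[(N2)] Any periodic point of $\Phi$ in a piece lies in a class of nonzero index for some iterate. So a multiple of its orbit is freely homotopic to a multiple of a periodic orbit of $F$.
\end{itemize}

Let $Y$ be the suspension of a pseudo-Anosov piece. Choose a Markov partition with a rectangle that misses the singularities and the boundary. A \dfn{word} is a closed path in the transition graph based at this rectangle. Each word determines a regular periodic orbit, possibly multiply covered, and concatenating words adds homology classes. The classes of words form a semigroup $\cS(Y)\subset H_1(Y;\Z)$.

\begin{lem}\label{words}
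The semigroup $\cS(Y)$ generates $H_1(Y;\Z)$ as a group. The closed cone it spans in $H_1(Y;\R)$ contains every periodic orbit of $\Phi$ in $Y$.
\end{lem}
\begin{proof}
If it did not generate, all words would lift to closed loops in some nontrivial connected finite abelian cover of $Y$. The lifted flow is again a pseudo-Anosov suspension, so it has a dense orbit. A segment of this orbit joining two different lifts of the rectangle gives a word that does not lift to a closed loop, a contradiction. For the second claim, a multiple of any periodic orbit is coded by a closed path in the graph. Repeat this path many times and join it to the base rectangle by fixed paths.
\end{proof}

\begin{thm}[Katok \cite{Katok, KM}]\label{katok}
A compactly supported ergodic measure of positive entropy for a smooth surface diffeomorphism is a weak limit of measures on hyperbolic periodic orbits that have transverse homoclinic points.
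\end{thm}

On a compact surface with boundary we apply this after extending the map to a closed surface. The measure gives no mass to the boundary, so the orbits obtained lie in the interior.

\begin{thm}[Poincar\'e--Birkhoff, in the form given in \cite{Guillou}]\label{PB}
Let $F$ be a fixed point free homeomorphism of the closed annulus, isotopic to the identity, with a lift that moves the two boundary lines in opposite directions. Then some essential simple closed curve in the interior is disjoint from its image.
\end{thm}

Finally, let $F$ be a homeomorphism of the open annulus isotopic to the identity, extended to the sphere by fixing the two ends. Write $x\to x'$ if every neighborhood of $x$ has a positive iterate meeting any given neighborhood of $x'$. Two points of the sphere are \dfn{Birkhoff equivalent} if they lie on a common cycle of such arrows.

\begin{thm}[Le Calvez and Tal {\cite[Theorems A and B]{LT22}}]\label{LT}
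Suppose that no compact invariant subset of the open annulus has positive topological entropy, and fix a lift of $F$.
\begin{enumerate}
\item Every point with relatively compact orbit has a rotation number, and this number is continuous on the set of nonwandering such points.
\item Birkhoff equivalent periodic points of the annulus have the same rotation number.
\end{enumerate}
\end{thm}

\section{Adapted open books}\label{books}

\subsection{Existence}
As in \cite{CDR}, the transverse surfaces come from holomorphic curves, and as in \cite{CDHR} we test them against invariant measures. For a degenerate form the homology classes of the approximating curves need not be bounded, and the proof is arranged so that this does no harm.

\begin{prop}\label{section}
Every contact form on $M$ has an adapted open book.
\end{prop}
\begin{proof}
Suppose not. For each $\Lambda$, the invariant measures on $N_\Lambda$ with zero asymptotic cycle push forward to a nonempty compact set of measures on $M$. These sets shrink as $\Lambda$ grows, so some measure $\mu$ belongs to all of them. We will find a $\Lambda$ for which this is impossible.

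\smallskip
{\em Step 1: curves that cross $\mu$.}
Let $T_0>0$ be a lower bound for the periods of all contact forms near $\lambda$. Fix $k$ so large that $L=L_k<kT_0$. Let $P$ be the compact union of the closed orbits of period at most $L$. We distinguish two cases. In the first, the support of $\mu$ contains $k$ distinct orbits. In the second it does not, so $\mu$ gives positive mass to a closed orbit $\gamma^0$, and we add $\gamma^0$ to $P$.

Choose nondegenerate forms $\lambda_n=e^{h_n}\lambda\to\lambda$ such that every closed orbit $\gamma\subset P$ is a smooth limit of closed orbits $\gamma_n$ of $\lambda_n$. To do so, take a dense sequence in the space of parametrized closed orbits in $P$. Make the first $n$ of them nondegenerate by a small change of the 2--jet of the form along them, and then make a much smaller generic perturbation. Choose adapted $J_n\to J$.

In the first case pick $z_1,\dots,z_k$ on distinct orbits in the support of $\mu$, and let $C_n$ be a curve of action at most $L$ through the points $(0,z_i)$. Pass to a subsequence with a limit $C$. Since $L<kT_0$, some $z=z_i$ lies on an orbit whose product with $\R$ is not contained in $C$. A small disk around $(0,z)$ in that product has boundary disjoint from $C$ and has positive intersection number with $C$. Both properties hold for nearby disks and $C_n$, when $n$ is large. So there are an open set $V\ni z$ and an $\epsilon>0$ such that, for large $n$,
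\begin{equation}\label{cross}
\text{every $\lambda_n$--trajectory through a point of $V$ meets $\pi(C_n)$ within time $\pm\epsilon$.}
\end{equation}
This stays true when we discard the trivial components of $C_n$, since a trivial component meeting one of the disks would contain its boundary. Note that $\mu(V)>0$.

In the second case put $V=\gamma^0$. For fixed $n$, take a small $J_n$--holomorphic disk transverse to $\R\times\gamma^0_n$ at its center. Take curves of action at most $L$ through $k$ distinct points of the disk, and pass to a limit as the points tend to the center. The limit contains $\R\times\gamma^0_n$ with multiplicity less than $k$. If no other component passed through the center, a smaller disk would have intersection number less than $k$ with the approximating curves, contrary to positivity of intersections. So a nontrivial component of the limit meets $\R\times\gamma_n^0$. Call it $C_n$.

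In both cases, after passing to a subsequence, the ends of $C_n$ converge to covers of closed orbits of $\lambda$. Let $\Lambda\subset P$ be their union and put $N=N_\Lambda$. For large $n$ the ends lie in a thin tube around $\Lambda$, so intersection with $\pi(C_n)$ defines a class $w_n\in H^1(N;\R)$.

\smallskip
{\em Step 2: the curves away from $P$.}
Let $K\subset M\setminus P$ be compact. There is an $\hbar>0$ such that, for large $n$, if $C_n$ meets $\{s\}\times K$ then its $d\lambda_n$--area in $[s-1,s+1]\times M$ is at least $\hbar$. Otherwise translates of the curves would converge in $(-1,1)\times M$ to a subvariety of zero $d\lambda$--area meeting $\{0\}\times K$. Such a subvariety is tangent to $\partial_s$ and $R$, so it consists of cylinders over closed orbits of period at most $L$, and these miss $K$.

Hence $C_n\cap(\R\times K)$ lies in a bounded number of slabs $[s-2,s+2]\times M$. This has two consequences.
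\begin{itemize}
\item[(a)] The classes $w_n$ are bounded on the image $H$ of $H_1(M\setminus P;\R)$ in $H_1(N;\R)$. Indeed, the value of $w_n$ on a loop in $M\setminus P$ is the integral over $C_n$ of a Thom form supported in some $K$.
\item[(b)] Given an orbit outside $P$, we can pass to a subsequence so that a ball around some point of the orbit misses $\pi(C_n)$ for all large $n$. Indeed, let $K$ be a neighborhood of an arc $\sigma$ of the orbit and take limits of the translated slabs. Each limit meets $\R\times\sigma$ in a finite set. Choose a point of $\sigma$ outside the projections of these sets.
\end{itemize}

\smallskip
{\em Step 3: ergodic measures.}
Let $\nu$ be an ergodic measure on $N$, and write $\nu(V)$ for the mass of the preimage of $V$. We claim that any subsequence has a further subsequence along which $\liminf w_n([\nu])\geq0$, with strict inequality if $\nu(V)>0$.

If $\nu$ lives on a closed orbit $\gamma\subset P\setminus\Lambda$, apply Lemma~\ref{positivity} to $\gamma_n$. Strictness comes from \eqref{cross} in the first case and from the choice of $C_n$ in the second.

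If $\nu$ lives on the torus over $\gamma\subset\Lambda$, the same argument works once we know that $w_n(b(\gamma_n))-w_n(b(\gamma))\to0$, where $b(\gamma)$ is placed on the boundary of a tube $S^1\times D^2$ around $\gamma$. Let $e\neq\gamma_n$ be an orbit at an end of $C_n$ that winds $d$ times along the tube; $d$ is bounded. The difference of the $D^2$--coordinates of $e$ and $\gamma_n$ is a nonzero $d$--periodic solution of a linear equation, whose coefficients converge to those of the linearized flow of $\gamma$. So its winding number is $d\theta$ for large $n$. In the homology of the tube with $\gamma_n$ and all such $e$ removed, the meridians of the orbits $e$ therefore cancel in $b(\gamma_n)-b(\gamma)$. What is left is $\theta_n-\theta$ times the meridian of $\gamma_n$, where $\theta_n$ is the rotation number of $\gamma_n$. Now $\theta_n\to\theta$, and $|w_n|\leq L/T_0$ on this meridian.

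Otherwise $\nu$ gives no mass to $P$. Choose a recurrent orbit that is generic for $\nu$ and for the indicator function of $V$. By (b) there is a ball $B\subset M\setminus P$ around one of its points $x$ that misses $\pi(C_n)$. For each time $T$ at which $x$ returns to the interior of $B$, close the trajectory inside $B$ to get a loop $c_T$. Then $[c_T]/T\to[\nu]$, so $[\nu]\in H$. By (a) we may assume that $w_n|_H$ converges to some $w$. For fixed $T$ and large $n$, the loop $c_T$ is homotopic in $M\setminus P$ to a $\lambda_n$--trajectory closed inside $B$, all of whose intersections with $\pi(C_n)$ are positive. So $w(c_T)\geq0$. If $\nu(V)>0$ we are in the first case, and \eqref{cross} shows that $w(c_T)$ grows at least linearly in $T$. Dividing by $T$ proves the claim.

\smallskip
By its choice, $\mu$ lifts to an invariant measure $\tilde\mu$ on $N$ with $[\tilde\mu]=0$. The mean of a bounded map to a finite dimensional vector space lies in the convex hull of its values. So by ergodic decomposition, the pair $([\tilde\mu],\tilde\mu(V))$ is a {\em finite} convex combination of pairs $([\nu],\nu(V))$ with $\nu$ ergodic. Since $\tilde\mu(V)>0$, Step 3 gives $w_n([\tilde\mu])>0$ for some $n$. This is a contradiction.
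\end{proof}

\subsection{Drift and models}
Fix an adapted open book with page $S$ and return map $f\colon S\to S$. Then $d\lambda$ is an area form on $\Int S$, and $f^*\lambda-\lambda$ is the differential of the return time.

Fix also a class $y\in H^1(M;\R)$, represented by a closed form $\eta$. Let $u_n(x)$ be the integral of $\eta$ along the trajectory from $x$ to $f^n(x)$. The \dfn{drift} of an $f$--invariant measure $\nu$ is $\int u_1\,d\nu$, the value of $y$ on its asymptotic cycle in the mapping torus. Every closed Reeb orbit $\gamma$ has a drift, with the same sign as $y(\gamma)$. For a binding orbit we use any invariant measure on the corresponding boundary circles. Drifts do not change when the binding is enlarged.

A \dfn{model} is an orientation preserving homeomorphism $F$ of a compact connected surface $\Sigma$, together with a local homeomorphism $\iota\colon\Int\Sigma\to\Int S$ such that $\iota\circ F=f^q\circ\iota$ for some $q\geq1$. The smooth structure and $\lambda$ pull back to $\Int\Sigma$. The class $y$ pulls back to the mapping torus of $F$, so $F$--invariant measures have drifts. For an ergodic measure $\nu$ on $\Int\Sigma$ the drift equals $\int u_q\circ\iota\,d\nu$, as one sees by closing up long recurrent trajectories.

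The map $f$ is a model. Iterates of models are models, and so are their blow-ups at interior periodic orbits. Suppose next that $\chi(\Sigma)<0$ and that $c$ is a reducing curve or a boundary circle. After iterating, $F$ preserves the oriented isotopy class of $c$ and lifts to the cover of $\Sigma$ with fundamental group $\langle c\rangle$. Adding the ideal points of a hyperbolic metric makes this cover a closed annulus, over which the lift extends. We call this model the \dfn{annulus of $c$}. Its two boundary rotation numbers are those of the normal form $\Phi$ on the boundary circles of the pieces on the two sides of $c$. If $c$ is a boundary circle, one of the two is instead the rotation number of $F$ on $c$.

An \dfn{annulus model} is a model on an annulus that preserves each boundary circle. Once a lift is fixed, the drift of a measure is an affine function $\delta$ of its rotation number.

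\begin{lem}\label{annulus}
Let $F$ be an annulus model.
\begin{enumerate}
\item If an open set $W\subset\Int\Sigma$ contains a neighborhood of one end, misses a neighborhood of the other, and satisfies $F(W)\subset W$, then $W\setminus F(W)$ has zero area.
\item Every rational number $j/k$ strictly between the boundary rotation numbers is the rotation number of an interior fixed point of $F^k$.
\end{enumerate}
\end{lem}
\begin{proof}
The difference between the areas of $W\setminus F(W)$ and $F(W)\setminus W$ is unchanged when $W$ is altered by a set of finite area. When $W$ is bounded by a smooth essential circle the difference is zero, because $F^*\lambda-\lambda$ is exact. This proves (1). If (2) failed, a lift of $F^k$ would induce a fixed point free map of a finite cover of $\Sigma$ satisfying the hypothesis of Theorem~\ref{PB}. That map is an annulus model, and a circle disjoint from its image contradicts (1).
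\end{proof}

\section{The group of Reeb links}\label{sec:group}

In Lemmas~\ref{unbounded} through~\ref{notwist} we assume that
\[y(\gamma)\geq0\quad\text{for every closed orbit }\gamma.\]
Our aim is to show that equality always holds. The first lemma says that trajectories returning near an orbit of positive drift must sometimes lose an arbitrarily large amount of $y$. The later ones use surface dynamics to rule this out.

\begin{lem}\label{unbounded}
Let $p\in\Int S$ be a periodic point of positive drift and let $D$ be a neighborhood of $p$. Then the numbers $u_n(x)$, for $n\geq0$ and $x,f^n(x)\in D$, are not bounded below.
\end{lem}
\begin{proof}
Suppose they are. Changing $\eta$ by an exact form, which changes the $u_n$ by a bounded amount, we may assume that $\eta(R)>a>0$ on a neighborhood $U$ of the closed orbit through $p$. There are a flow box $U_0$ around $p$ and a constant $C$ such that $\int_\sigma\eta\geq-C$ for every trajectory $\sigma$ with both endpoints in $U_0$. Let $T\geq C/a$ be a positive multiple of the period. Choose a closed ball $B\subset U_0$ around $p$ so small that trajectories starting in $B$ stay in $U$ for time $T$ and are then in $U_0$. It follows that $\int_\sigma\eta\geq0$ for every trajectory from $B$ to $B$.

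Let $h\geq0$ be a nonzero function supported in the interior of $B$, and put $\lambda_s=e^{sh}\lambda$ for $0\leq s\leq1$. Take $h$ so small that $\eta$ exceeds $a$ on all their Reeb fields in $B$. Outside $B$, a closed orbit $\gamma$ of $\lambda_s$ is either a closed orbit of $\lambda$ or a union of $\lambda$--trajectories from $B$ to $B$. So $y(\gamma)$ is at least $a$ times the time $\gamma$ spends in $B$. For every Reeb link $\alpha$ of $\lambda_s$ in the class $\Gamma$ of Theorem~\ref{weyl}, we get
\begin{equation}\label{derivative}
\int_\alpha\partial_s\lambda_s=\int_\alpha h\lambda_s\leq K,\qquad K=\frac{y(\Gamma)\max h}{a}.
\end{equation}

Fix $k$. Approximate the path $\lambda_s$ smoothly by a generic path $\lambda'_s$, which is nondegenerate for almost every $s$. The function $c_k(\lambda'_s)$ is Lipschitz by Theorem~\ref{weyl}(1). Near a nondegenerate parameter there are finitely many Reeb links of bounded period, and they vary smoothly. So by Theorem~\ref{weyl}(2), for almost every $s$ the derivative of $c_k(\lambda'_s)$ is $\int_\alpha\partial_s\lambda'_s$ for some Reeb link $\alpha$ of class $\Gamma$ and period $c_k(\lambda'_s)$. As the approximation improves, such links subconverge to links of the forms $\lambda_s$ in the class $\Gamma$. Thus \eqref{derivative} gives
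\[c_k(\lambda_1)\leq c_k(\lambda)+K.\]
The constant $K$ is independent of $k$, and $\lambda_1$ has larger volume than $\lambda$. This contradicts Theorem~\ref{weyl}(3).
\end{proof}

\begin{lem}\label{homoclinic}
A hyperbolic periodic point in $\Int S$ with a transverse homoclinic point has zero drift.
\end{lem}
\begin{proof}
The lifts of powers of $f$ to the universal cover $\widetilde S$ form a group $G\cong\pi_1(N_\Lambda)$. Integrating $\eta$ gives a homomorphism $y\colon G\to\R$ and a continuous function $\psi$ on $\widetilde S$ such that
\begin{equation}\label{cocycle}
u_n(x)=y(g)+\psi(gx)-\psi(x)
\end{equation}
whenever $g$ lifts $f^n$. Call $g$ \dfn{forward} if $n>0$. A forward element with a fixed point satisfies $y(g)\geq0$.

Suppose that the given point has positive drift. By the Birkhoff--Smale theorem it belongs to a horseshoe for an iterate of $f$. This lies in a square $Q_0$ with coordinates $(s,t)\in[-1,1]^2$, which we lift to $\widetilde S$. Stable arcs cross $Q_0$ vertically and unstable arcs horizontally. Each branch of each iterate of the horseshoe is a forward element of $G$ carrying a vertical strip onto a horizontal strip. These strips cross $Q_0$ and miss the two sides of $Q_0$ parallel to them.

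Periodic points of positive drift are dense in the horseshoe, because any finite itinerary can be followed by a long stay near the given point. So we can choose such a point $p$, and a rectangle $Q$ around $p$ bounded by stable and unstable arcs of periodic points, together with the following data.
\begin{itemize}
\item Vertical strips $V_1,V_2$ separating $p$ from the left and right sides of $Q$, and forward elements $k_j$ carrying $V_j$ onto a horizontal strip.
\item Horizontal strips $H_1,H_2$ separating $p$ from the bottom and top of $Q$, and forward elements $h_i$ carrying a vertical strip onto $H_i$.
\end{itemize}
Let $B$ be the closed band of $Q$ between $H_1$ and $H_2$, and let $D\subset B$ be the open rectangle around $p$ enclosed by the four strips. We will show that $y(g)$ is bounded below on forward elements with $gD\cap D\neq\emptyset$. By \eqref{cocycle}, this contradicts Lemma~\ref{unbounded}.

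Points on the vertical sides of $Q$ converge exponentially to periodic orbits of nonnegative drift, so $u_n$ is bounded below there, uniformly in $n$. Similarly $u_n\circ f^{-n}$ is bounded below on the horizontal sides. Hence if $y(g)$ is sufficiently negative, \eqref{cocycle} shows that
\begin{equation}\label{sides}
g(\text{vertical sides of }Q)\cap Q=\emptyset,\qquad gQ\cap(\text{horizontal sides of }Q)=\emptyset.
\end{equation}
Assume this, and let $z$ and $gz$ lie in $D$. Join $z$ to a vertical side of $Q$ by a path in $B$. By \eqref{sides}, the image of the path leaves $Q$ through a vertical side. So for some $j$, the set $gB$ contains a path crossing $V=V_j\cap Q$ from left to right.

Put $E_i=V\cap g(H_i\cap Q)$, and define $\Psi\colon E_1\cup E_2\to Q_0$ to be $h_i^{-1}g^{-1}$ on $E_i$. Extend $s\circ\Psi$ to a continuous function $\sigma\colon V\to(-1,1)$. The function $s\circ k_j-\sigma$ has opposite signs on the two vertical sides of $V$. So its zero set contains a continuum $K$ joining the top of $V$ to the bottom. This continuum meets $gB$, and by \eqref{sides} it is not contained in $gQ$.

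Now consider $\tau=t\circ\Psi-t\circ k_j$ on $E_i$. We have $|t\circ k_j|<1$, while $t\circ h_i^{-1}$ equals $1$ on one long edge of $H_i$ and $-1$ on the other. So $\tau$ has one sign, which we call inner, on the image of the edge adjacent to $B$, and the opposite sign on the image of the other edge. Suppose that $\tau$ has no zero in $K$. Consider the points of $K$ that lie in $gB$, or lie in some $E_i$ with $\tau$ of the inner sign. They form a nonempty proper closed subset of $K$. It is also open, because the images of the vertical sides of $Q$ miss $V$. This is impossible.

So there is an $x\in K\cap E_i$ with $\tau(x)=0$. Then $k_jx=\Psi(x)$, that is, $x$ is fixed by the forward element $gh_ik_j$. Therefore $y(g)\geq-y(h_i)-y(k_j)$, which is the required bound.
\end{proof}

\begin{lem}\label{pA}
In any model, $y$ vanishes on the suspension of every pseudo-Anosov piece.
\end{lem}
\begin{proof}
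By Theorem~\ref{katok} and Lemma~\ref{homoclinic}, ergodic measures of $f$ with positive entropy have zero drift. The same holds in any model $F$. Indeed, such a measure lives in the interior, and the countable-to-one map $\iota$ preserves its entropy.

Suppose that $y$ is nonzero on the suspension of a pseudo-Anosov piece. We use Handel's shadowing argument \cite{Handel} to find an ergodic measure with positive entropy and nonzero drift. By Lemma~\ref{words} some word $a$ has $y(a)\neq0$. Take a word $b$ that does not commute with $a$. For large $k$, the words $a^kb$ and $ba^k$ are distinct and have the same length and the same nonzero value of $y$. Replace $F$ and $\Phi$ by the iterate given by this length. Concatenations of the two words define a compact $\Phi$--invariant set $X_0$ in the base rectangle. It carries an ergodic measure $\nu_0$ of positive entropy, which is a limit of periodic orbits in $X_0$, all with the same nonzero drift.

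On the universal cover of $\Sigma$, let $d^+$ and $d^-$ be the pseudo-distances obtained by minimizing the two transverse measures of a path. The parts of a path outside the lifts of our piece count for nothing. Lifts of $\Phi$ multiply $d^\pm$ by $r^{\pm1}$, where $r>1$. On each lift of the piece, $d=d^++d^-$ is comparable to the singular flat distance. So two points over $X_0$ that are $d$--close are close in the usual sense.

Take corresponding lifts $\widetilde F$ and $\widetilde\Phi$. They are within some $d$--distance $C$ of each other. By (N1), each periodic point $x_0\in X_0$ has a Nielsen equivalent periodic point $x$ of $F$. For corresponding lifts of these points, the numbers $d_n^\pm=d^\pm(\widetilde F^nx,\widetilde\Phi^nx_0)$ are periodic in $n$ and satisfy
\[d^+_{n+1}\geq rd^+_n-C,\qquad d^-_{n+1}\leq r^{-1}d_n^-+C.\]
So they are bounded by a constant $C'$ independent of $x_0$. Let $(x,x_0)$ and $(x',x_0')$ be two such pairs, with $x$ and $x'$ so close that their iterates are within $d$--distance $1$ for $|n|\leq k$. Then $d^\pm(x_0,x_0')\leq(2C'+1)r^{-k}$. Thus $x\mapsto x_0$ is well defined and uniformly continuous on $\Sigma$, and it extends to a semiconjugacy from a compact $F$--invariant set onto $X_0$.

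Take periodic orbits converging to $\nu_0$, and let $\nu$ be a weak limit of their partners. Then $\nu$ has nonzero drift and projects to $\nu_0$. Since $\nu_0$ is ergodic, almost every ergodic component of $\nu$ projects to $\nu_0$ and so has positive entropy. They cannot all have zero drift, which is a contradiction.
\end{proof}

It remains to deal with twisting between periodic pieces. Theorem~\ref{LT} is not immediately available, since an annulus may contain horseshoes of zero drift. We first pass to an annulus that avoids them.

\begin{lem}\label{clean}
Suppose that some annulus model has two different nonnegative boundary drifts. Then there is such an annulus model in which no interior periodic orbit has zero drift.
\end{lem}
\begin{proof}
Call the given model $A$, and call its boundary circle of larger drift the inner one. Choose signs so that $\delta$ is decreasing. Let $\rho_-$ and $\rho_+$ be the inner and outer rotation numbers, let $\rho_0$ be the zero of $\delta$, and choose rational numbers $\rho_1,\rho_2$ with
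\[\rho_-<\rho_1<\rho_2<\rho_+\leq\rho_0.\]

View $A$ as a round annulus in the plane. Using the chosen lift, its periodic orbits become closed braids. For distinct orbits $x$ and $x'$, let $\lk(x,x')$ be their linking number divided by the product of their periods. Say that $x'$ is \dfn{inside} $x$ if it can be homotoped into the inner boundary of the mapping torus in the complement of $x$. In that case $\lk(x,x')$ equals the rotation number $\rho(x)$.

For a finite set $Z$ of interior periodic orbits, blow up $Z$ and let $A(Z)$ be the annulus of the inner boundary circle. Put $A(\emptyset)=A$. An interior periodic orbit of $A(Z)$ projects to an orbit $x$ of $A$ that is inside every member of $Z$.

We claim that the boundary rotation numbers of $A(Z\cup\{x\})$ are then $\rho_-$ and $\rho(x)$. Blow up $Z\cup\{x\}$ and consider the piece next to the inner boundary. As $\delta$ is not constant, $y$ is nonzero on the core of $A$, so this piece is periodic by Lemma~\ref{pA}. Let $\rho$ be its rotation number. Exactly two of its boundary circles are essential in $A$. There is at least one other, and each of the others encloses points of $Z\cup\{x\}$. An enclosed orbit has rotation number $\rho$. If $x$ is not enclosed, it lies beyond the second essential circle and some $x'\in Z$ is enclosed. Then each of $x$ and $x'$ is inside the other, so $\rho(x)=\lk(x,x')=\rho(x')=\rho$. This proves the claim.

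Suppose now that every $A(Z)$ with boundary rotation numbers $\rho_-$ and $\rho_1$ has an interior periodic orbit with rotation number $\rho_0$. By the claim and Lemma~\ref{annulus}(2), we can then build an infinite sequence of orbits with rotation numbers
\[\rho_2,\ \rho_1,\ \rho_0,\ \rho_2,\ \rho_1,\ \rho_0,\ \ldots,\]
each found in $A(Z)$ for the set $Z$ of its predecessors. Let $x_i$ and $x_i'$ be the $i$th orbits with rotation numbers $\rho_1$ and $\rho_2$. Their periods are bounded. Along a subsequence they converge to two periodic orbits, which are disjoint because their rotation numbers differ. So $\lk(x_i,x_j')$ is constant for large $i$ and $j$ in the subsequence. But it equals $\rho_1$ when $i<j$ and $\rho_2$ when $i>j$. This contradiction shows that some $A(Z)$ has the required properties.
\end{proof}

\begin{lem}\label{notwist}
No annulus model has two different nonnegative boundary drifts.
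\end{lem}
\begin{proof}
Otherwise let $F$ be the model given by Lemma~\ref{clean}. Let $I$ be the open interval between its boundary rotation numbers, so that $\delta>0$ on $I$. By Theorem~\ref{katok} and Lemma~\ref{homoclinic}, a compact invariant set of positive entropy in the interior would produce an interior periodic orbit of zero drift. So Theorem~\ref{LT} applies to the interior.

Lemma~\ref{annulus}(2) gives three periodic points with different rotation numbers in $I$. By Theorem~\ref{LT}(2), one of them, $p$, is Birkhoff equivalent to neither end. We claim that some neighborhood $D$ of $p$ has relatively compact orbit.

If not, there are points $x_i\to p$ whose orbits come closer and closer to an end. Since $F$ preserves area, almost every point is either recurrent in both time directions or tends to an end in both time directions. Moving the $x_i$ slightly and passing to a subsequence, we may assume that they are all of the same one of these two kinds. If they are recurrent, then $p\to e\to p$ for some end $e$, contrary to the choice of $p$. Otherwise we may assume that they all travel from an end $e'$ to an end $e$, so $e'\to p\to e$. By the choice of $p$ we have $e\neq e'$, and $e\to e'$ fails. So the forward orbit $W$ of a small open neighborhood of $e$ misses a neighborhood of $e'$. By Lemma~\ref{annulus}(1), the set $F^{-n}(W)\setminus W$ has zero area for every $n>0$. But for some $n$ it contains a neighborhood of a point on the orbit of $x_i$. This proves the claim.

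By Poincar\'e recurrence, the closure $K$ of the orbit of $D$ consists of nonwandering points. By Theorem~\ref{LT}(1), we may shrink $D$ so that all rotation numbers on $D$, and hence on $K$, lie in a compact subinterval of $I$. Then every invariant measure on $K$ gives $u_q\circ\iota$ a positive mean. As $K$ is compact, the Birkhoff sums of this function are bounded below on $K$. So the $u_n$ are bounded below on $\iota(D)$, contradicting Lemma~\ref{unbounded} for $\iota(p)$.
\end{proof}

We need one more elementary fact.

\begin{lem}\label{semigroup}
Let $\cS$ be a nonempty subsemigroup of a finitely generated abelian group $H$. Suppose that every homomorphism $H\to\R$ that is nonnegative on $\cS$ vanishes on $\cS$. Then $\cS$ is a subgroup.
\end{lem}
\begin{proof}
The convex cone generated by $\cS$ in $H\otimes\R$ lies in no half-space of its span, so it equals its span. Given $a\in\cS$, we can therefore write $-a$ as a nonnegative real combination of elements $a_i\in\cS$, and hence as a nonnegative rational one. Clearing denominators and torsion gives $ka+\sum k_ia_i=0$ with integers $k\geq2$ and $k_i\geq0$. So $-a\in\cS$.
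\end{proof}

\begin{thm}\label{group}
For every contact form $\lambda$ on a closed connected 3--manifold $M$, the set $\RR(\lambda)$ is a subgroup of $H_1(M;\Z)$. In particular, every closed Reeb orbit is a component of a null-homologous Reeb link.
\end{thm}
\begin{proof}
The semigroup $\RR(\lambda)$ is nonempty by \cite{Taubes07}. By Lemma~\ref{semigroup}, it suffices to rule out a class $y$ that is nonnegative on all closed orbits and positive on one. Suppose that $y$ is such a class, and take an adapted open book from Proposition~\ref{section}.

If all closed orbits had the same drift, it would be positive, and the period of every Reeb link $\alpha$ would be at most a constant times $y(\alpha)$. This is impossible, since the links of class $\Gamma$ in Theorem~\ref{weyl} have unbounded periods. So two closed orbits have different drifts. Add both to the binding.

If the page is now an annulus, it contradicts Lemma~\ref{notwist}. Otherwise it has negative Euler characteristic. Label each boundary circle by its drift, and each piece by the drift of its periodic orbits. This is well defined and nonnegative, by (N2) for periodic pieces and by Lemma~\ref{pA} for pseudo-Anosov ones. The page is connected and the labels are not all equal. So some reducing curve or boundary circle has different labels on its two sides. Its annulus contradicts Lemma~\ref{notwist}.
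\end{proof}

\section{Hyperbolic manifolds}\label{sec:hyp}

\begin{thm}\label{allclasses}
Let $M$ be irreducible and let $X$ be a hyperbolic piece of its JSJ decomposition. For every contact form $\lambda$, the group $\RR(\lambda)$ contains the image of $H_1(X;\Z)$. In particular, if $M$ is hyperbolic then every class in $H_1(M;\Z)$ is represented by a Reeb link.
\end{thm}
\begin{proof}
Take any adapted open book and view $N_\Lambda$ as the exterior of the binding. Its boundary tori and the suspensions of the reducing curves form a family $\mathcal T$ of disjoint tori in $M$. Each complementary region is either Seifert fibered or the suspension of a pseudo-Anosov piece.

A compressible torus $T\in\mathcal T$ bounds a region $Z$ that is a solid torus or lies in a ball. Call such a region \dfn{small}. The groups $\pi_1(T)$ and $\pi_1(Z)$ have the same cyclic image in $\pi_1(M)$, so $\pi_1(M\setminus Z)$ surjects onto $\pi_1(M)$. Since $\pi_1(M)$ is not cyclic, two small regions cannot cover $M$. They are therefore nested or disjoint.

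Cut $M$ along the incompressible members of $\mathcal T$. After an isotopy, $X$ lies in one of the resulting components $M'$, and $\pi_1(M')$ injects into $\pi_1(M)$. This component is the union of one complementary region $Y$ of $\mathcal T$ and some maximal small regions. By van Kampen's theorem, $\pi_1(M')$ is obtained from $\pi_1(Y)$ by killing subgroups of the fundamental groups of boundary tori.

If $Y$ were Seifert fibered, the quotient of $\pi_1(M')$ by the normal cyclic subgroup generated by a fiber would be the fundamental group of a 2--orbifold. The group $\pi_1(X)$ has no nontrivial normal cyclic subgroup, so it would embed in this quotient. That is impossible, as $\pi_1(X)$ is neither virtually free nor virtually a surface group.

So $Y$ is the suspension of a pseudo-Anosov piece, and the image of $H_1(Y;\Z)$ in $H_1(M;\Z)$ contains that of $H_1(X;\Z)$. By (N1), the image of $\cS(Y)$ lies in $\RR(\lambda)$. The result now follows from Lemma~\ref{words} and Theorem~\ref{group}.
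\end{proof}

\begin{thm}\label{single}
Let $\lambda$ be a contact form on a closed hyperbolic 3--manifold $M$ with no contractible closed orbit. Then there is a $\kappa>0$ such that every class in $H_1(M;\Z)$ contains at least $e^{\kappa T}$ closed orbits of period at most $T$, for all sufficiently large $T$ (depending on the class).
\end{thm}
\begin{proof}
By Theorem~\ref{allclasses}, finitely many closed orbits generate $H_1(M;\Z)$ as a semigroup. Take an adapted open book whose binding contains them. As in the previous proof, $M$ is the union of some small regions and the suspension $Y$ of a pseudo-Anosov piece, and the image of $\cS(Y)$ generates $H_1(M;\Z)$ as a group.

We claim that $\cS(Y)$ maps onto $H_1(M;\Z)$. If not, Lemma~\ref{semigroup} gives a nonzero $y\in H^1(M;\R)$ that is nonnegative on $\cS(Y)$. Some binding orbit $\gamma$ has $y(\gamma)<0$. It lies in a maximal small region $Z$, which must be a solid torus with $y$ injective on $\pi_1(Z)$. A loop in $Z$ on which $y$ vanishes is therefore contractible. Since $\pi_1(M)$ is torsion free, no multiple of a closed Reeb orbit is freely homotopic to such a loop.

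It follows that $y$ is nonzero on each binding orbit in $Z$. By (N2) it is also nonzero on each periodic orbit of $\Phi$ that lies on $\partial Z\subset\partial Y$ or in a piece inside $Z$. On $\partial Z$ its sign is positive, by Lemma~\ref{words}. On each piece inside $Z$ its sign is constant. This is clear for a periodic piece. If a pseudo-Anosov piece had orbits of both signs, it would have words of both signs by Lemma~\ref{words}. Their values are commensurable, so some concatenation of them would have $y=0$.

On the way from $Y$ to $\gamma$, the sign must therefore change across some torus of $\mathcal T$ in $Z$. The annulus of the corresponding curve has boundary drifts of opposite signs. The zero of $\delta$ is rational, again because the values of $y$ on $Z$ are commensurable. Lemma~\ref{annulus}(2) now gives a periodic orbit that is homotopic into this torus and has $y=0$. This contradiction proves the claim.

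It remains to count. Take words $a$ and $b$ that do not commute and, by the claim, a word $e$ such that $abe$ is null-homologous in $M$. Given $h\in H_1(M;\Z)$, take a word $w$ of class $h$. The $2^n$ words
\[wv_1\cdots v_n,\qquad v_i\in\{abe,\ bae\},\]
are distinct and have class $h$ and length $l=|w|+n|abe|$. At most $O(l2^{n/2})$ of them are proper powers, since a proper power is determined by its exponent and its first half. The Markov coding is boundedly finite-to-one, and it is one-to-one over all but finitely many periodic orbits. So for large $n$ these words give at least $2^n/(2l)$ distinct regular orbits of $\Phi$ of least period $l$.

Each of these is alone in its fixed point class, so they represent distinct primitive conjugacy classes in $\pi_1(N_\Lambda)$. By (N1) they give distinct orbits of $f$ of least period $l$. Only finitely many primitive conjugacy classes contain periodic orbits of $f$ on $\partial S$, so for large $n$ all of these orbits are interior. They are thus distinct closed Reeb orbits of class $h$, with period at most $l$ times the maximal return time. Since $|abe|$ does not depend on $h$, neither does the resulting exponential rate.
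\end{proof}

\end{document}
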